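\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\dH}{d_{\rm H}}
\newcommand{\dTV}{d_{\rm TV}}

\begin{document}

\title[Single Ring Ensemble and Coulomb Gas]{A Pointwise Coupling between the Single Ring Ensemble and a Coulomb Gas}
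\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bi-unitarily invariant complex $n\times n$ matrices with prescribed singular values. We prove that their eigenvalues can be coupled with a determinantal Coulomb gas in such a way that, with probability close to one, corresponding points have exactly the same phase, while their moduli are related by one smooth map at distance $O(1/n)$ from the identity. The order $1/n$ is optimal. The coupling includes all $n$ eigenvalues if the singular values stay away from zero and infinity, and all but an arbitrarily small fraction for any non-degenerate limit law on $(0,\infty)$. For random singular values with linear statistics of bounded variance, the gas can be taken independent of the singular values. We also show that, in the bounded case, the characteristic polynomials of the matrix and of the gas agree up to a bounded factor in the whole plane, and we determine the leading order of the maximum.
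\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How much do the singular values of a matrix say about its eigenvalues? For an individual matrix the answer consists of Weyl's inequalities~\cite{Weyl} and the determinant identity, and Horn~\cite{Horn} showed that there are no further constraints. Much more can be expected for the bi-unitarily invariant random matrix
\begin{equation}\label{model}
X=U'\sqrt a\,U .
\end{equation}
Here $U$ and $U'$ are independent Haar unitary $n\times n$ matrices, and $a$ is the diagonal matrix of the squared singular values $a_1,\ldots,a_n>0$.

On the macroscopic scale the relation is the single ring theorem. It was predicted by Feinberg and Zee~\cite{FZ} and proven by Guionnet, Krishnapur and Zeitouni~\cite{GKZ}, see also Ref.~\cite{RV}, with the limit law of Haagerup and Larsen~\cite{HL}. Local versions are due to Benaych-Georges~\cite{BG} and to Bao, Erd\H os and Schnelli~\cite{BES}. The latter describes the bulk on all scales polynomially larger than the eigenvalue spacing $n^{-1/2}$. Fluctuations for analytic test functions were found in Ref.~\cite{BGR}.

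At finite $n$, Kieburg and K\"osters~\cite{KK} proved that the law of the singular values and the law of the eigenvalues determine each other. They also identified the ensembles whose eigenvalues form a Coulomb gas, that is, have a density proportional to
\begin{equation}\label{gas}
\prod_{i<j}|w_i-w_j|^2\prod_{j=1}^n e^{-nV(\log|w_j|^2)},\qquad w\in\C^n .
\end{equation}
This happens precisely when $a$ is drawn from a polynomial ensemble of derivative type. The gas~\eqref{gas} is determinantal and is understood in great detail, see e.g.\ Refs.~\cite{AHM,HW,Charlier,Peilen}. Kieburg and K\"osters proposed to use their relation for the fine statistics of large matrices and for the joint statistics of eigenvalues and singular values. The second proposal was taken up in Refs.~\cite{AK,Allard}, which treat correlations between one eigenvalue and several singular values. Outside the special class, and in particular for fixed $a$, the eigenvalue law is not of the form~\eqref{gas}.

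Our main result is that for large $n$ the general ensemble is nevertheless a Coulomb gas, point by point. Let $V$ be the potential which reproduces the Haagerup--Larsen law of $a$. In Theorem~\ref{thm:main} we put the eigenvalues $z_j$ of $X$ and the points $w_j$ of the gas on one probability space such that, with probability at least $1-\epsilon$,
\begin{equation}\label{intro}
w_j=z_j\exp\Big(-\frac{G(\log|z_j|^2)}{2n}\Big),\qquad \|G\|_{C^2}\le C_\epsilon .
\end{equation}
The function $G$ is random but the same for all $j$. If the singular values are bounded above and below and do not concentrate at one point, Eq.~\eqref{intro} holds for all $j=1,\ldots,n$ at once, including both edges of the ring. Without such bounds it holds after discarding a small fraction of the innermost and outermost points. No moment condition and no regularity of the singular values is needed.

The displacement in Eq.~\eqref{intro} is of order $1/n$, and every mutual distance changes only by a factor $1+O(1/n)$. Therefore the coupling does more than compare finitely many points in a microscopic window. It also applies to quantities which involve all eigenvalues and all scales, such as extreme gaps or the maximum of the characteristic polynomial. Moreover it answers the question about joint statistics, away from a hard edge. In ensembles like those of Feinberg and Zee, the gas can be chosen independent of $a$, so that the singular values act on the eigenvalues only through the function $G$.

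The closest analogues we know are the approximate transport maps for Hermitian matrix models~\cite{BFG,FG}. Our construction is different. It starts from the observation, contained in the Harish transform of Ref.~\cite{KK}, that the eigenvalue moduli are distributed like the pivots of a Gram--Schmidt procedure, see also Refs.~\cite{Kostlan,Reddy}. We reveal the pivots one by one and show that the influence of the past on the next pivot is essentially a shift of order $1/n$, which we absorb in $G$. The phases are then coupled by comparing two random permutations.

Section~\ref{sec:prelim} collects the notation and the auxiliary estimates. The coupling is stated and constructed in Section~\ref{sec:main}. In Section~\ref{sec:impl} we draw the consequences for joint statistics and characteristic polynomials, and Section~\ref{sec:concl} lists open questions.

\section{Preliminaries}\label{sec:prelim}

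We first describe which gas belongs to a given $a$, see Subsection~\ref{sub:profile}. Subsection~\ref{sub:label} contains the exact structure shared by the matrix and the gas. Subsections~\ref{sub:dist} and~\ref{sub:schur} provide the probabilistic and the matrix estimates.

\subsection{Profiles \& Potentials}\label{sub:profile}

For $x\in[0,1]$ and $\varrho>0$ put
\begin{equation}\label{Fa}
F_a(x,\varrho):=\frac1n\sum_{i=1}^n\frac{a_i-\varrho}{D_i},\qquad D_i:=x\varrho+(1-x)a_i .
\end{equation}
We have
\begin{equation}\label{Fder}
\partial_\varrho F_a=-\frac1n\sum_i\frac{a_i}{D_i^2},\qquad \partial_xF_a=\frac1n\sum_i\frac{(a_i-\varrho)^2}{D_i^2}.
\end{equation}
Thus $F_a(x,\cdot)$ has a unique zero $\varrho_a(x)\in[\min a_i,\max a_i]$, which is non-decreasing in $x$. For $x>0$ it satisfies
\begin{equation}\label{tstar}
\frac1n\sum_i\frac1{1+t_*a_i}=x,\qquad t_*:=\frac{1-x}{x\varrho_a(x)} .
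\end{equation}
This is the Haagerup--Larsen formula for the squared radius of the disk containing a fraction $x$ of the eigenvalues. We call $\psi_a:=\log\varrho_a$ the \emph{profile} of $a$. Note that $\psi_{a^{-1}}(x)=-\psi_a(1-x)$.

We fix $L\geq1$ and $\delta_-,\delta_+\geq0$ with $\delta_-+\delta_+<1/3$, and we set
\[
\I:=[2\delta_-,1-2\delta_+],\qquad \I':=[\tfrac32\delta_-,1-\tfrac32\delta_+],
\]
\[
\K:=\{k:\,2\delta_-<k/n\le1-2\delta_+\},\qquad \J:=\{j:\,3\delta_-<j/n\le1-3\delta_+\}.
\]
For $\delta_\pm=0$ both index sets equal $\{1,\ldots,n\}$.

\begin{definition}[Matched Pairs]\label{def:matched}
The pair $(a,V)$ is \emph{matched} if
\begin{enumerate}[(M1)]
\item at most $\delta_-n$ of the $a_i$ are smaller than $1/L$, and at most $\delta_+n$ are larger than $L$;
\item $V\in C^4(\R)$, $V''\geq1/L$, and $|V'(0)|,|V''|,|V'''|,|V''''|\le L$;
\item the inverse function $\psi:=(V')^{-1}$ satisfies $\|\psi-\psi_a\|_{C^2(\I)}\le L/n$.
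\end{enumerate}
We abbreviate $\psi_k:=\psi(k/n)$.
\end{definition}

Unless stated otherwise, constants depend only on $L$, $\delta_\pm$ and the exponent $p\geq2$ of the probabilistic norm $\|\cdot\|_p$. Statements are meant for large $n$, uniformly over matched pairs. The norm $\|\cdot\|$ of a matrix is the operator norm.

\begin{lemma}[Existence of the Potential]\label{lem:profile}
Under {\rm(M1)}, the profile $\psi_a$ and each of its derivatives is $O(1)$ on $\I'$. Suppose in addition that the numbers $a_i/(1+a_i)$ have empirical variance at least $1/L$. Then there is a $V$ such that $(a,V)$ is matched, with a larger constant depending only on $L$ and $\delta_\pm$.
\end{lemma}

\begin{proof}
If $\delta_-=0$ then $\varrho_a\geq1/L$. Otherwise Eq.~\eqref{tstar} gives $x\le\delta_-+L/t_*$, whence $\varrho_a(\frac32\delta_-)\geq c$. Applying this also to $a^{-1}$ we obtain $c\le\varrho_a\le C$ on $\I'$. For $x\in\I'$ and such $\varrho$ we have $c(1+a_i)\le D_i\le C(1+a_i)$. Hence all derivatives of $F_a$ are bounded and $\partial_\varrho F_a\le-c$, and the implicit function theorem proves the first claim. The variance condition gives $\partial_xF_a\geq c$, so that $\psi_a'\geq c$. We extend $\psi_a$ from $\I$ to $\R$, preserving such bounds on its first three derivatives, and let $V'$ be the inverse function.
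\end{proof}

\begin{remark}[Inversion]\label{rem:inv}
The map $X\mapsto X^{-1}$ exchanges $\delta_-$ and $\delta_+$. The inverted points $1/w_j$ form the gas with potential $V(-y)+(1+1/n)y$, and this potential is matched with $a^{-1}$ after enlarging $L$. Thus the case $\delta_-=0<\delta_+$ of Theorem~\ref{thm:main} follows from the case $\delta_+=0<\delta_-$. (The proof is unaffected if an endpoint of $\J$ next to the discarded ranks moves by one.) In the rest of this section and in the proofs of Section~\ref{sec:main} we therefore assume that \emph{either $\delta_->0$ or $\delta_-=\delta_+=0$}.
\end{remark}

\subsection{Labelled Radii}\label{sub:label}

Points in the plane are always numbered by increasing modulus, with ties broken uniformly at random.

\begin{definition}[Labelling]\label{def:label}
A random vector $Y\in\R^n$ is a \emph{labelling} of a random configuration $z$ of $n$ points if the following holds.
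\begin{enumerate}[(i)]
\item The measure $\exp(-\sum_kky_k)\,\PP(Y\in dy)$ is invariant under permutations.
\item The configuration $z$ is distributed like $\{e^{Y_j/2+\imath\theta_j}\}_{j\le n}$, where, given $Y$, the phases $\theta$ have a density proportional to $|\det[e^{k(Y_j/2+\imath\theta_j)}]_{j,k=1,\ldots,n}|^2$.
\end{enumerate}
\end{definition}

Exchanging two coordinates in (i) shows that
\begin{equation}\label{mono}
\PP(Y_k>t)\le\PP(Y_l>t)\qquad\text{for }k<l,\ t\in\R .
\end{equation}

Let $S_k$ be the inverse of the upper left $k\times k$ corner of $(X^*X)^{-1}=U^*a^{-1}U$. Equivalently, $S_k$ is the Gram matrix of the first $k$ columns of $X$ after projecting out the remaining columns. We define
\begin{equation}\label{Ydef}
Y_k:=\log(S_k)_{kk},\qquad\text{so that}\qquad Y_1+\cdots+Y_k=\log\det S_k .
\end{equation}
Let $\F_k$ be generated by the spectra of $S_k,\ldots,S_n$. These $\sigma$-algebras increase as $k$ decreases, and $Y_k$ is $\F_{k-1}$-measurable. Conjugating $X^*X$ by ${\rm U}(k)\oplus1$ does not change the spectra of $S_k,\ldots,S_n$. Hence $S_k$ is unitarily invariant given $\F_k$. In particular,
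\begin{equation}\label{step}
\Law(e^{Y_k}\,|\,\F_k)=\Law(u^*S_ku\,|\,\F_k),
\end{equation}
where $u$ is independent and uniform on the unit sphere of $\C^k$.

For the gas, let $\xi_1,\ldots,\xi_n$ be independent with the densities
\begin{equation}\label{qk}
q_k(y)\propto e^{ky-nV(y)} .
\end{equation}
By (M2) the variables $\sqrt n(\xi_k-\psi_k)$ are uniformly sub-Gaussian. The next lemma restates Kostlan's theorem~\cite{Kostlan} and the factorization of the Harish transform in Ref.~\cite{KK}.

\begin{lemma}[Two Labellings]\label{lem:label}
The vector $\xi$ is a labelling of the gas~\eqref{gas}, and $Y$ is a labelling of the eigenvalues of $X$.
\end{lemma}

\begin{proof}
Suppose that a configuration has the density $\prod_{i<j}|z_i-z_j|^2F(y)$, where $y_j=\log|z_j|^2$ and $F$ is symmetric. In the variables $(y,\theta)$ its density is proportional to $|\det[z_j^k]|^2F(y)$. Integrating out the phases leaves the symmetrization of $e^{\sum ky_k}F(y)$. Hence a vector with density proportional to $e^{\sum ky_k}F(y)$ is a labelling. This settles the gas.

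Next let $X$ have a bi-unitarily invariant density $f$, and put $F(y)=\int f(e^{y/2}+t)\,dt$, where $t$ runs over the strictly lower triangular matrices. By the Schur decomposition the symmetric eigenvalue density has the above form with this $F$, up to a constant. In particular $F$ is symmetric. Gram--Schmidt orthogonalization starting from the last column writes $X$ as a unitary matrix times $e^{Y/2}+t$, with a Jacobian proportional to $e^{\sum kY_k}$. So $Y$ is a labelling. Both properties in Definition~\ref{def:label} are preserved under weak limits, which gives the claim for fixed $a$.
\end{proof}

Labellings also allow us to describe a part of the configuration without reference to the other points. For a set $A\subset\{1,\ldots,n\}$ with $|A|=|\J|$ and $y\in\R^{\J}$, we define a probability measure on the bijections $\tau:\J\to A$ and a function of $\theta\in[0,2\pi)^{\J}$ by
\begin{equation}\label{pi}
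\pi_{A,y}(\tau)\propto e^{\sum_{j\in\J}\tau(j)y_j},\qquad
\Psi_{A,y}(\theta):=\sum_\tau\sgn(\tau)\sqrt{\pi_{A,y}(\tau)}\,e^{\imath\sum_{j\in\J}\tau(j)\theta_j}.
\end{equation}

\begin{lemma}[Phases in an Annulus]\label{lem:phase}
Let $Y$ be any labelling of a configuration $z$. Let $y_j=Y_{\sigma(j)}$ be its increasing rearrangement, and put $A=\sigma(\J)$ and $y=(y_j)_{j\in\J}$.
\begin{enumerate}[(a)]
\item Given $(A,y)$, the restriction $\sigma|_\J$ has the law $\pi_{A,y}$.
\item If $\theta$ has the conditional density $|\Psi_{A,y}|^2$ with respect to the normalized Haar measure, then $(e^{y_j/2+\imath\theta_j})_{j\in\J}$ is distributed like $(z_j)_{j\in\J}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Definition~\ref{def:label}(i), the law of $\sigma$ given $y_1,\ldots,y_n$ is proportional to $e^{\sum_j\sigma(j)y_j}$. This gives (a). For (b) we take the Laplace expansion of $\det[e^{k(y_j/2+\imath\theta_j)}]$ along the rows $\J$. The complementary minors belonging to different column sets $A$ are orthogonal functions of the phases $\theta_j$, $j\notin\J$. Integrating out these phases therefore gives a mixture of the densities $|\Psi_{A,y}|^2$. The weight of $A$ is proportional to $\sum_{\sigma:\sigma(\J)=A}e^{\sum_j\sigma(j)y_j}$, which is its conditional probability.
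\end{proof}

\subsection{Distances between Laws}\label{sub:dist}

We use the total variation distance and the Hellinger distance $\dH(p,q)=\|\sqrt p-\sqrt q\|_{L^2}$. They satisfy $\dTV\le\dH\le\sqrt{2\dTV}$, they are invariant under injective maps, and $\dH^2$ is subadditive over products. We need a simple form of the bound by the Hellinger process~\cite{KLS}.

\begin{lemma}[Chain Rule]\label{lem:chain}
Let $Z_1,\ldots,Z_N$ be adapted to a filtration $(\mathcal G_i)_{i\geq0}$, let $p_i$ be the conditional density of $Z_i$ given $\mathcal G_{i-1}$, and let $g_i$ be non-random densities. Then, for $0<\epsilon<1$,
\[
\E\,\dTV\Big(\Law(Z|\mathcal G_0),\bigotimes_ig_i\Big)\le\epsilon+\PP\Big(\sum_i\dH(p_i,g_i)^2>\epsilon^2\Big).
\]
\end{lemma}

\begin{proof}
We argue conditionally on $\mathcal G_0$. From the first index at which the sum exceeds $\epsilon^2$, we replace the $Z_i$ by independent samples from the $g_i$. This index is predictable, so we may assume that the sum never exceeds $\epsilon^2$. Put $\Lambda=\prod_i(g_i/p_i)(Z_i)$. The variable $\sqrt\Lambda/\prod_i(1-\frac12\dH(p_i,g_i)^2)$ has mean one, whence $\E\sqrt\Lambda\geq1-\epsilon^2/2$. Let $P=\Law(Z)$ and $P'=\bigotimes g_i$. Integrating backwards from $i=N$ gives $\E[\Lambda;Z\in B]\le P'(B)$ for all Borel sets $B$. By the Cauchy--Schwarz inequality,
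\[
1-\epsilon^2/2\le\sqrt{P(B)P'(B)}+\sqrt{P(B^c)P'(B^c)},
\]
and this implies $|P(B)-P'(B)|\le\epsilon$.
\end{proof}

There will be $n$ steps, so each of them must be known with a precision $o(n^{-1/2})$. This requires three cumulants. For $\kappa=(\kappa_1,\kappa_2,\kappa_3)$ let
\[
\omega_\kappa(r):=\frac{e^{-\zeta^2/4}}{(2\pi\kappa_2)^{1/4}}\Big(1+\frac{\kappa_3}{12\kappa_2^{3/2}}(\zeta^3-3\zeta)\Big),\qquad\zeta:=\frac{r-\kappa_1}{\sqrt{\kappa_2}} .
\]
We write $Z\approx_k\kappa$ if the density $p$ of $Z$ satisfies $\|\sqrt p-\omega_\kappa\|_{L^2}=O(1/k)$. As long as the skewness $\kappa_3/\kappa_2^{3/2}$ of both triples is bounded, we have
\begin{equation}\label{omega}
\|\omega_\kappa-\omega_{\kappa'}\|_{L^2}\le C\sum_{j=1}^3\kappa_2^{-j/2}|\kappa_j-\kappa_j'| .
\end{equation}
For a Hermitian $k\times k$ matrix $S$ we put $m_1=\frac1k\tr S$ and $m_j=\frac1k\tr(S-m_1)^j$ for $j=2,3$.

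\begin{lemma}[One Step]\label{lem:one}\
\begin{enumerate}[(a)]
\item Let $S$ be non-random with $0<\|S-m_1\|\le C_0\sqrt{m_2}$. Then, with a constant depending on $C_0$,
\[
u^*Su\approx_k(m_1,\ m_2/k,\ 2m_3/k^2).
\]
\item Let $\|G\|_{C^2(\R)}\le C_0$, define $\xi_k^G$ by $\xi_k^G-G(\xi_k^G)/n=\xi_k$, and put $b:=\frac12(\psi'+\psi''/\psi')$. Then, with $\psi$, its derivatives and $b$ evaluated at $x=k/n$, and with a constant depending on $C_0$,
\[
\exp\xi_k^G\approx_n\Big(e^{\psi}\Big(1+\frac{b+G(\psi)}n\Big),\ \frac{e^{2\psi}\psi'}n,\ \frac{e^{3\psi}(\psi''+3\psi'^2)}{n^2}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts follow from Laplace's method. Suppose that the density of $Z$ equals $\exp({\rm const}-kJ(r)+B(r)+O(1/k))$ for $|r-r_0|\le c$ and has mass $O(k^{-2})$ elsewhere. Suppose also that $J'(r_0)=0$, that $J''\geq c$, and that $J$ and $B$ are bounded in $C^4$ and $C^2$. By Taylor's formula the square root of the density of $\zeta=\sqrt{kJ''(r_0)}(Z-r_0)$ is, in this range, a constant times
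\[
e^{-\zeta^2/4}\Big(1+\frac1{2\sqrt k}\Big(\frac{B'\zeta}{J''^{1/2}}-\frac{J'''\zeta^3}{6J''^{3/2}}\Big)\Big)+O(k^{-1}e^{-c\zeta^2}),
\]
with the derivatives taken at $r_0$. The correction is odd, so the constant is $(2\pi)^{-1/4}+O(1/k)$. Thus
\begin{equation}\label{laplace}
Z\approx_k\Big(r_0+\frac{B'}{kJ''}-\frac{J'''}{2kJ''^2},\ \frac1{kJ''},\ -\frac{J'''}{k^2J''^3}\Big).
\end{equation}

(a) We may assume that $m_1=0$, $m_2=1$ and that $k$ is large. Let $s_i$ be the eigenvalues of $S$ and let $e_i$ be independent standard exponential variables. The sum $\sum_i(s_i-r)e_i$ is distributed like $u^*Su-r$ times an independent Gamma variable of shape $k$. Evaluating its density at zero by Fourier inversion, and shifting the contour by a small real $\vartheta$, we find the density of $u^*Su$,
\[
p(r)=\frac{k-1}{2\pi}\int_\R\prod_i\big(1-(\vartheta+\imath t)(s_i-r)\big)^{-1}dt,\qquad|r|\le c .
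\]
We choose $\vartheta=\vartheta(r)=r-m_3r^2+O(r^3)$ such that the numbers $v_i=(s_i-r)/(1-\vartheta(s_i-r))$ have sum zero. They are bounded and $\frac1k\sum v_i^2\geq\frac12$. Hence $\prod_i|1-\imath tv_i|^{-1}\le(1+ct^2)^{-ck}$ and
\[
\int_\R\prod_i(1-\imath tv_i)^{-1}dt=\Big(2\pi\Big/\sum_iv_i^2\Big)^{1/2}(1+O(1/k)).
\]
So $p$ has the required form with $J=\frac1k\sum\log(1-\vartheta(s_i-r))$ and $B=-\frac12\log(\frac1k\sum v_i^2)$. The remaining mass is exponentially small by concentration on the sphere. Since $J'=\vartheta$, we have $J''(0)=1$ and $J'''(0)=-2m_3$, while $B'(0)=-m_3$. Now Eq.~\eqref{laplace} gives (a).

(b) The density of $\xi_k^G$ is proportional to $\exp(ky-nV(y)+G(y)(V'(y)-x)+O(1/n))$. We apply Eq.~\eqref{laplace} with $n$ in place of $k$, in the variable $r=e^y$, to $J=V(y)-xy$ and $B=G(y)(V'(y)-x)-y$. At $r_0=e^{\psi}$ we have $r_0^2J''=V''$, $r_0^3J'''=V'''-3V''$ and $r_0B'=GV''-1$. It remains to insert $V''=1/\psi'$ and $V'''=-\psi''/\psi'^3$.
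\end{proof}

Part (a) says nothing for bounded $k$. For these last steps we use a property of the GUE. For a vector $y$ we introduce the coordinates
\begin{equation}\label{helmert}
\eta_k(y):=y_k-\frac1k\sum_{l\le k}y_l,\qquad k\geq2 .
\end{equation}
They are mutually orthogonal linear forms, and they determine $y$ up to a common shift of its entries.

\begin{lemma}[Diagonal of the GUE]\label{lem:gue}
Let $H$ be an $M\times M$ GUE matrix with $\E|H_{ij}|^2=1$, and let $\eta_k$ be the coordinates~\eqref{helmert} of its diagonal. Fix $k_0$. Condition $(\eta_2,\ldots,\eta_{k_0})$ on the spectrum of $H$ and on $(\eta_k)_{k>k_0}$. Then the expected total variation distance of this conditional law from $\bigotimes_{k=2}^{k_0}\Nor(0,1-1/k)$ is at most $C(k_0)M^{-1/2}$.
\end{lemma}

\begin{proof}
We use Stein's method with infinitesimal rotations, in the spirit of Ref.~\cite{CM}. For $i\neq j$ let $\mathcal X_{ij}$ be the vector field $H\mapsto\frac12[H_{ij}E_{ij}-H_{ji}E_{ji},H]$, where $E_{ij}$ are the matrix units. It preserves the spectrum, acts on functions of the diagonal as $|H_{ij}|^2(\partial_i-\partial_j)$, and has divergence $H_{jj}-H_{ii}$. Therefore
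\[
\E\,\mathcal X_{ij}F=\E\,(H_{ii}-H_{jj})F .
\]
Fix $2\le k\le k_0$ and write $\zeta:=\eta_k/\sqrt{1-1/k}=\sum_{i\le k_0}v_iH_{ii}$, where $v$ is a unit vector with $\sum v_i=0$. For $j>k_0$ let $\beta_j=\prod_{l\le k_0}|H_{lj}|^2$, and let $\beta_{ij}$ be the same product without the factor $l=i$. Let $f$ be a smooth function of the diagonal and the spectrum, and let $\partial_v$ act on the diagonal only. Taking $F=v_i\beta_{ij}f$ and summing over $i\le k_0$ we obtain
\[
\E[\beta_j\,\partial_vf]=\E\Big[f\sum_{i\le k_0}v_i\big((H_{ii}-H_{jj})\beta_{ij}-\mathcal X_{ij}\beta_{ij}\big)\Big].
\]
Given the $k_0\times k_0$ corner of $H$, the coefficients of $\partial_vf$ and $f$ are independent and identically distributed in $j$. Their conditional means are $1$ and $\zeta$, because $\mathcal X_{ij}\beta_{ij}$ is odd in $H_{ij}$. Averaging over $j$ gives
\[
|\E[\partial_vf-\zeta f]|\le C(k_0)M^{-1/2}(\|f\|_\infty+\|\partial_vf\|_\infty).
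\]
For a smooth test function with values in $[0,1]$, Stein's equation in the variable $\zeta$ has a solution with $|f|,|\partial_vf|\le2$. Here the spectrum and the other $\eta_l$ are parameters. Thus replacing $\eta_k$ by an independent copy changes the joint law by at most $C(k_0)M^{-1/2}$ in total variation. We do this for $k=2,\ldots,k_0$ in turn.
\end{proof}

\subsection{Schur Complements}\label{sub:schur}

That the pivots follow the profile to leading order is familiar from the theory of Lyapunov exponents~\cite{Newman,Kargin}. We need a considerably higher precision.

\begin{lemma}[Moments of $S_k$]\label{lem:mom}
Let $x=k/n$ and $l/n$ lie in $\I'$, let $j\le3$, and evaluate $\varrho=\varrho_a$ and $\psi_a$ at $x$.
\begin{enumerate}[(a)]
\item We have $\PP(\|S_k\|>C)\le e^{-cn}$ and
\begin{gather*}
\|\tr S_k^j-\E\tr S_k^j\|_p\le C\sqrt x,\qquad\|(S_k^j)_{kk}-\E(S_k^j)_{kk}\|_p\le Cn^{-1/2},\\
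\Var(\tr S_k-\tr S_l)\le C|k-l|/n .
\end{gather*}
\item $\E\tr S_k=k\varrho+O(1/n)$.
\item For $k\in\K$ we have $\E\,m_2(S_k)=x\varrho^2\psi_a'+O(1/n)$. If moreover $x\geq x_0>0$, then
\[
2\,\E\,m_3(S_k)=x^2\varrho^3(\psi_a''+3\psi_a'^2)+O_{x_0}(n^{-1/2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $U=(U_1,U_2)$, where $U_1$ has $k$ columns, and put
\[
T:=U_1S_kU_1^*,\qquad Q:=U_2(U_2^*aU_2)^{-1}U_2^*,\qquad\Pi:=aQ .
\]
The matrices $a^{-1/2}Ta^{-1/2}$ and $a^{1/2}Qa^{1/2}$ are complementary orthogonal projections. Hence $T=(1-\Pi)a$, and $1-\Pi$ is an idempotent of rank $k$ with the same range as $U_1$.

Let $P_+$ and $P_-$ be the coordinate projections onto $\{a_i\le L\}$ and $\{a_i\geq1/L\}$. Let $1/\nu$ be the smaller one of the least singular values of $P_+U_1$ and $P_-U_2$. Each of these two matrices is either an isometry or a block of $U$ with at least $cn$ more rows than columns. Write a Haar isometry as $g(g^*g)^{-1/2}$ with $g$ Gaussian. A Gaussian block of this shape has a least singular value below $t\sqrt n$ with probability at most $(Ct)^{cn}$, see Ref.~\cite{CD}. It follows that $\|\nu\|_p\le C$ and $\PP(\nu>C)\le e^{-cn}$. Moreover
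\[
\|T\|,\|Q\|\le L\nu^2,\qquad\|1-\Pi\|\le\nu\|P_+(1-aQ)\|\le\nu(1+L^2\nu^2).
\]

The derivatives along $U\mapsto e^{s\Xi}U$, with $\Xi$ anti-Hermitian, are
\begin{equation}\label{var}
\begin{gathered}
\dot Q=(1-\Pi^*)\Xi Q-Q\Xi(1-\Pi),\qquad\dot\Pi=T\Xi Q-\Pi\Xi(1-\Pi),\\
\dot T=\Pi\Xi T-T\Xi\Pi^* .
\end{gathered}
\end{equation}
Each term contains a factor of rank $k$. So for bounded non-random $B$ the gradients of $\tr Q$, $\tr B\Pi$, $\tr BT$ and $\tr T^j$ have Hilbert--Schmidt norm at most $C\nu^C\sqrt k$. The gradient of $(S_k^j)_{kk}=(U^*T^jU)_{kk}$ has bounded rank. When $k$ is replaced by $l$, the matrices $T$ and $\Pi$ change by rank $|k-l|$, since the above projections are nested. Hence the gradient of $\tr S_k-\tr S_l$ has rank $O(|k-l|)$. Now (a) follows from the inequality
\begin{equation}\label{poincare}
\|f-\E f\|_p\le C_pn^{-1/2}\big\|\,\|\nabla f\|_{\rm HS}\big\|_p,
\end{equation}
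a consequence~\cite{AS} of the logarithmic Sobolev inequality on ${\rm U}(n)$~\cite{MM}.

(b) By invariance $\E\dot Q=0$, and by linearity this holds for all complex $\Xi$. Contracting indices gives $k\,\E Q=\E[\tr Q\,(1-\Pi)]$. Put $t=\E\tr Q/k$, $\tilde t=\tr Q/k-t$ and $B=a(1+ta)^{-1}$. The identity becomes
\[
\E\Pi=tB+B\,\E[\tilde t(1-\Pi)],\qquad\E T=B-B\,\E[\tilde t\,T].
\]
If $\delta_+=0$ then $\|B\|\le L$. If $\delta_+>0$, then $U_2^*aU_2$ has at least $\delta_+n/2$ eigenvalues not exceeding $L$, by interlacing, and $k\geq cn$ by Remark~\ref{rem:inv}. In that case $t$ and the number $t_*$ of Eq.~\eqref{tstar} lie in $[c,C]$, and again $B$ is bounded. We take traces and use Eq.~\eqref{poincare}. The covariances are $O(k^{-1}\sqrt x\sqrt x)$, so that
\[
n-k=t\tr B+O(1/n),\qquad\E\tr S_k=\tr B+O(1/n).
\]
The matrix $B_*=a(1+t_*a)^{-1}$ satisfies $t_*\tr B_*=n-k$ and $\tr B_*=k\varrho$. Furthermore
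\[
B_*-B=(t-t_*)BB_*,\qquad tB-t_*B_*=(t-t_*)BB_*a^{-1},
\]
and in both cases $\tr BB_*\le C\tr BB_*a^{-1}$. Hence $\tr B-\tr B_*=O(1/n)$.

(c) The matrix $S_{k-1}$ is the Schur complement of the last diagonal entry of $S_k$. With $b_j=(S_k^j)_{kk}$ this means
\begin{equation}\label{rec}
\tr S_k-\tr S_{k-1}=\frac{b_2}{b_1},\qquad\tr S_k^2-\tr S_{k-1}^2=\frac{2b_3}{b_1}-\frac{b_2^2}{b_1^2}.
\end{equation}
Let $\mu_j=\E b_j=\frac1k\E\tr S_k^j$, so that $\mu_1=\varrho+O(1/(kn))$. When taking expectations in Eq.~\eqref{rec} we may replace $b_j$ by $\mu_j$ at the cost $O(1/n)$. This follows from (a) by Taylor expansion, using $b_j/b_1\le\|S_k\|^{j-1}$ on the negligible event $b_1<\mu_1/2$. The first identity and (b) give
\[
\mu_2=\phi+O(1/n),\qquad\phi:=\varrho(x\varrho)'=\varrho^2(1+x\psi_a').
\]
We average the second identity over the $\lfloor\sqrt n\rfloor$ consecutive indices ending at $k$. In each step $\mu_3$ changes by $O(1/k)$, because the perturbation has rank one. Therefore
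\begin{align*}
2\mu_3&=\varrho(x\phi)'+\phi^2/\varrho+O_{x_0}(n^{-1/2})\\
&=\varrho^3\big(2+6x\psi_a'+3x^2\psi_a'^2+x^2\psi_a''\big)+O_{x_0}(n^{-1/2}).
\end{align*}
Passing to central moments with the help of (a) completes the proof.
\end{proof}

Since $e^{Y_k}=(S_k)_{kk}$, parts (a) and (b) show that
\begin{equation}\label{rigid}
\PP(|Y_k-\psi_k|>n^{-2/5})=O(n^{-10}),\qquad k\in\K .
\end{equation}
The same holds for $\xi_k$. For small $k/n$ the spectrum of $S_k$ is narrow, and we need a separate estimate. Put
\begin{equation}\label{gk}
g_k:=\Nor(d_k,v_k),\qquad d_k:=\psi_k-\frac1k\sum_{l\le k}\psi_l,\qquad v_k:=\Big(1-\frac1k\Big)\frac{\psi'(k/n)}n .
\end{equation}

\begin{lemma}[Small Complements]\label{lem:small}
Let $\delta_\pm=0$. For $2\le k\le n$ we have
\[
\E\,\dH\big(\Law(\eta_k(Y)|\F_k),g_k\big)^2\le C\Big(\frac1n+\frac1{k^2}\Big).
\]
Moreover $\|\log\det S_k-\sum_{l\le k}\psi_l\|_2\le C\sqrt{k/n}$.
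\end{lemma}

\begin{proof}
Now the spectrum of $S_k$ lies in $[1/L,L]$, and $S_k$ is a Lipschitz function of $U$. By Lemma~\ref{lem:mom} we have $\E Y_l=\psi_l+O(1/n)$ and $\E\log m_1=\psi_k+O(1/n)$, where $m_j=m_j(S_k)$. The last claim follows from this and Eq.~\eqref{poincare}.

Let $x=k/n$, $\bar b=\frac1n\tr a^{-1}$ and $D=S_k^{-1}-\bar b$. The matrix $D$ is a corner of the traceless matrix $U^*(a^{-1}-\bar b)U$. For each unit vector $v$ we have $\PP(|v^*Dv|>t)\le2e^{-cnt^2}$. A net of size $e^{Ck}$ gives $\PP(\|D\|>C\sqrt x)\le e^{-k}$ and $\E\|D\|^p\le Cx^{p/2}$. Also $\|S_k-m_1\|\le C\|D\|$.

Put $\ell=\log m_1-\frac1k\log\det S_k$. As functions of $S_k$, the quantities $\ell$, $m_2$ and $m_3$ have the gradients
\[
\tfrac1k(m_1^{-1}-S_k^{-1}),\qquad\tfrac2k(S_k-m_1),\qquad\tfrac3k((S_k-m_1)^2-m_2).
\]
By Eq.~\eqref{poincare} their standard deviations are $O(1/n)$, $O(1/n)$ and $O(x^{3/2}/k)$. The means of $\ell$ and $m_2$ are already known. For the third one we expand
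\[
m_3=-\bar b^{-6}k^{-1}\tr D^3+O\big(\|D\|^4+\|D\|^2|\tr D|/k\big).
\]
By the Weingarten formula all third moments of the entries of $D$ are $O(n^{-2})$, because tracelessness leaves only the terms with $\tr(a^{-1}-\bar b)^3$. Thus $\E\tr D^3=O(kx^2)$. In addition $\|\tr D\|_2\le C\sqrt x$. Altogether,
\[
\|\ell-d_k\|_2\le\frac Cn,\qquad\Big\|\frac{m_2}{km_1^2v_k}-1\Big\|_2\le\frac Ck,\qquad\frac{\|m_3\|_2}{x^{3/2}\sqrt k}\le\frac C{\sqrt n}+\frac C{k^{3/2}} .
\]

Outside an event of probability $O(k^{-2})$ we have $m_2\geq cx$ and $\|D\|\le C\sqrt x$, so that Lemma~\ref{lem:one}(a) applies. By Eqs.~\eqref{step} and~\eqref{omega}, the expected squared Hellinger distance between $\Law(e^{Y_k}/m_1|\F_k)$ and $\Nor(1,v_k)$ is $O(1/n+1/k^2)$. The latter law has distance $O(n^{-1/2})$ from the exponential of $\Nor(0,v_k)$. Finally $\eta_k(Y)=\log(e^{Y_k}/m_1)+\ell$, and shifting a Gaussian of variance $v_k$ by $\ell-d_k$ costs $O(\sqrt n\,|\ell-d_k|)$.
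\end{proof}

\section{Main Results}\label{sec:main}

The cumulants in Lemma~\ref{lem:one}(a), evaluated with Lemma~\ref{lem:mom}, agree with those in Lemma~\ref{lem:one}(b), except for a random shift of the mean. This is what makes the coupling possible. We state it in Subsection~\ref{sub:thm}, couple the radii in Subsection~\ref{sub:radii} and the phases in Subsection~\ref{sub:phases}.

\subsection{Coupling between Eigenvalues and Coulomb Gas}\label{sub:thm}

For $G\in C^2(\R)$ we define the radial map
\[
\Phi_G(z):=z\exp\Big(-\frac{G(\log|z|^2)}{2n}\Big),\qquad\Phi_G(0):=0 .
\]

\begin{theorem}[Pointwise Coupling]\label{thm:main}
Let $L\geq1$, $\delta_\pm\geq0$ with $\delta_-+\delta_+<1/3$, and $\epsilon>0$. There are $C_\epsilon$ and $n_0$, depending only on these numbers, with the following property. Let $n\geq n_0$ and let $(a,V)$ be matched. Then the matrix~\eqref{model} with its eigenvalues $z_j$, the gas~\eqref{gas} with its points $w_j$, and a random function $G$ with $\|G\|_{C^2(\R)}\le C_\epsilon$ can be defined on one probability space such that, with probability at least $1-\epsilon$,
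\begin{equation}\label{coupling}
w_j=\Phi_G(z_j)\quad\text{and}\quad|w_j-z_j|\le\frac{C_\epsilon}n\qquad\text{for all }j\in\J .
\end{equation}
For $\delta_\pm=0$ this includes all $n$ eigenvalues.
\end{theorem}

\begin{remark}[Scope]\label{rem:scope}
Suppose only that the empirical law of $a$ converges weakly to a probability measure $\mu$ on $(0,\infty)$ which is not a point mass. By Lemma~\ref{lem:profile} the theorem applies with arbitrarily small $\delta_\pm>0$ and a potential $V=V_n$. We may take $\delta_+=0$ if $\|a\|$ is bounded and $\delta_-=0$ if $\|a^{-1}\|$ is bounded. If the $a_i$ are the quantiles of $\mu$, the sum~\eqref{Fa} and its derivatives are within $O(1/n)$ of the corresponding integrals. Then a single smooth $V$ serves for all $n$.
\end{remark}

\begin{remark}[Optimality]
Let $\delta_\pm=0$. The sum $\sum\log|z_j|^2=\log\det a$ is constant. The sum $\sum\log|w_j|^2$ is distributed like $\sum\xi_k$, which is asymptotically normal with a variance bounded below. Hence no coupling achieves $\max_j|z_j-w_j|=o(1/n)$ with a probability bounded away from zero.
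\end{remark}

\subsection{Coupling of the Radii}\label{sub:radii}

\begin{lemma}[Radii]\label{lem:radii}
For every $\epsilon>0$ and large $n$ there is a coupling of $Y$, $\xi$ and a random function $G$ with $\|G\|_{C^2}\le C_\epsilon$ such that, with probability at least $1-\epsilon$,
\begin{equation}\label{radii}
\xi_k=Y_k-G(Y_k)/n\qquad\text{for all }k\in\K .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to construct $G$ such that the right hand sides of Eq.~\eqref{radii} have a joint law within $\epsilon$ of $\bigotimes_{k\in\K}q_k$ in total variation. Then we take a maximal coupling and add the other $\xi_k$ independently.

If $\delta_->0$ we put $x_0=2\delta_-$, and only Step~1 is needed. If $\delta_\pm=0$ we put $x_0=\alpha$ with a small $\alpha>0$. A second small parameter $h$, with $1/h$ an integer, is chosen after $\alpha$. Finally $n$ tends to infinity.

\medskip
\emph{Step 1: the labels $k\in\K$ with $k/n>x_0$.} In this step constants may depend on $x_0$, but not on $h$ unless indicated. With $x=k/n$ and $b$ as in Lemma~\ref{lem:one}, we define the $\F_k$-measurable shift
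\[
\Gamma_k:=n\big(e^{-\psi_k}m_1(S_k)-1\big)-b(x).
\]
By Lemma~\ref{lem:mom}(b),
\[
\Gamma_k=n\big(e^{\psi_a(x)-\psi(x)}-1\big)-b(x)+\frac{\tr S_k-\E\tr S_k}{xe^{\psi(x)}}+O(1/n).
\]
The first two terms are bounded and Lipschitz in $x$, by (M2) and (M3). So Lemma~\ref{lem:mom}(a) yields
\begin{equation}\label{Gamma}
\|\Gamma_k\|_4\le C,\qquad\E(\Gamma_k-\Gamma_l)^2\le C|k-l|/n .
\end{equation}

We divide $(x_0,1-2\delta_+]$ into $1/h$ intervals $I_i$ of equal length. Let $k_i$ be the largest label with $k_i/n\in I_i$. Put $\gamma_i=\Gamma_{k_i}$ if $|\Gamma_{k_i}|\le1/h$, and $\gamma_i=0$ otherwise. Let $\chi_i:\R\to[0,1]$ be smooth, compactly supported in the interior of $I_i$, and equal to one on a subinterval of relative length $1-h$. We set
\[
G_i:=\gamma_i\,\chi_i\circ V',\qquad Z_k:=Y_k-G_i(Y_k)/n\quad\text{for }k/n\in I_i .
\]
Then $\|G_i\|_{C^2}\le C_h$. The function $G_i$ is $\F_k$-measurable, i.e.\ it is known before $Y_k$ is revealed.

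With probability $1-o(1)$ we have $\|S_k\|\le C$ and $|\tr S_k^j-\E\tr S_k^j|\le n^{1/10}$ for $j\le3$ and all $k$ considered here. On this event Lemma~\ref{lem:mom}(c) and (M3) give
\[
\frac{m_2(S_k)}k=\frac{e^{2\psi}\psi'+O(n^{-9/10})}n,\qquad\frac{2m_3(S_k)}{k^2}=\frac{e^{3\psi}(\psi''+3\psi'^2)+O(n^{-1/2})}{n^2},
\]
while $m_1(S_k)=e^{\psi}(1+(b+\Gamma_k)/n)$ by definition. The distance between $\Law(Z_k|\F_k)$ and $q_k$ equals the distance between $\Law(e^{Y_k}|\F_k)$ and the law of $\exp\xi_k^{G_i}$ for frozen $G_i$. Hence Lemma~\ref{lem:one} and Eqs.~\eqref{step} and~\eqref{omega} show that
\[
\dH(\Law(Z_k|\F_k),q_k)^2\le\frac Cn\big(\Gamma_k-\gamma_i\chi_i(k/n)\big)^2+C_hn^{-9/5}.
\]
By Eq.~\eqref{Gamma} the expectations of the right hand sides add up to at most $Ch+o(1)$. We apply Lemma~\ref{lem:chain} with decreasing $k$ and find that the joint law of the $Z_k$ is within $Ch^{1/3}+o(1)$ of $\bigotimes q_k$.

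By Eq.~\eqref{rigid}, with probability $1-o(1)$ we have $G_{i'}(Y_k)=0$ whenever $k\in\K$ and $k/n\notin I_{i'}$. So $Z_k=Y_k-G(Y_k)/n$ with $G=\sum_iG_i$. This proves the lemma for $\delta_->0$.

\medskip
\emph{Step 2: the labels $k\le N:=\lfloor\alpha n\rfloor$, up to a common shift.} Now $\delta_\pm=0$. Step~1 cannot be continued to the end, because $\F_N$ determines $Y_1+\cdots+Y_N$. We claim instead that, with $C$ independent of $\alpha$,
\begin{equation}\label{claim}
\limsup_{n\to\infty}\E\,\dTV\Big(\Law\big((\eta_k(Y))_{2\le k\le N}\big|\F_N\big),\bigotimes_{k=2}^Ng_k\Big)\le C\alpha^{1/3}.
\end{equation}
Fix $k_0\geq1/\alpha$. For the coordinates $k_0<k\le N$ the bound follows from Lemmas~\ref{lem:chain} and~\ref{lem:small}. It remains to show that $(\eta_k(Y))_{k\le k_0}$ is asymptotically independent of these coordinates and of $\F_N$, and has the right law.

Fix $M>k_0$, and suppose that $S_M$ has a simple spectrum $s$. Given $\F_M$, the spectra of the corners $S_k^{-1}$, $k<M$, are uniformly distributed on the Gelfand--Tsetlin polytope of $s^{-1}$, see Ref.~\cite{Bary}. We pass to the logarithms of the eigenvalues of the $S_k$. This preserves the interlacing and produces the density $\prod_{k<M}\det S_k^{-1}\propto e^{\sum_{k\le M}kY_k}$ on the polytope of $\log s$. Consequently $(Y_1,\ldots,Y_M)$ is distributed like the diagonal of a unitarily invariant matrix with spectrum $\log s$, reweighted by $e^{\sum ky_k}$.

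Let $\lambda$ be the vector $\log s$, centred and multiplied by $\sqrt{n/\psi'(0)}$. Let $\nu_\lambda$ be the law of the coordinates~\eqref{helmert} of the diagonal of a unitarily invariant matrix with spectrum $\lambda$. We have shown that the conditional law of $\sqrt{n/\psi'(0)}\,(\eta_k(Y))_{k\le M}$ has a density $\exp O_M(\|\lambda\|/\sqrt n)$ with respect to $\nu_\lambda$. The map $\lambda\mapsto\nu_\lambda$ is continuous in total variation at simple spectra, since $\nu_\lambda$ is a linear image of the uniform measure on the polytope.

In the notation of the proof of Lemma~\ref{lem:small} we have $\log S_M=-\log\bar b-D/\bar b+O(\|D\|^2)$, and
\[
D=(g^*g)^{-1/2}g^*(a^{-1}-\bar b)g\,(g^*g)^{-1/2}
\]
with an $n\times M$ Gaussian matrix $g$. By Eq.~\eqref{Fder}, $\psi_a'(0)=\frac1n\tr(a^{-1}-\bar b)^2/\bar b^2$. Hence the central limit theorem shows that $\lambda$ converges in law to the centred spectrum of the $M\times M$ GUE. In particular it is simple with probability $1-o(1)$. After the same rescaling, $g_k$ converges to $\Nor(0,1-1/k)$.

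We can now apply Lemma~\ref{lem:gue}. Given $\F_M$ and $(\eta_k(Y))_{k_0<k\le M}$, the law of $(\eta_k(Y))_{k\le k_0}$ has expected distance at most $C(k_0)M^{-1/2}+o(1)$ from $\bigotimes_{k=2}^{k_0}g_k$. This conditioning includes $\F_N$ and all $\eta_k(Y)$ with $k>k_0$. Letting $M\to\infty$ proves Eq.~\eqref{claim}.

The coordinates $(\eta_k(\xi))_{k\le N}$ are within $C\alpha^{1/3}$ of $\bigotimes g_k$, too. Indeed, $q_k$ has Hellinger distance $O(n^{-1/2})$ from $\Nor(\psi_k,\sigma_k^2)$, where $\sigma_k^2=\psi'(k/n)/n$. So at the cost $O(\sqrt\alpha)$ we may take the $\xi_k$ Gaussian. Let $\Sigma_k=\sum_{l\le k}\xi_l$ and $r_k=\sigma_k^2/\sum_{l\le k}\sigma_l^2=1/k+O(1/n)$. Given $\Sigma_k,\ldots,\Sigma_N$, the variable $\eta_k(\xi)$ is Gaussian with mean $d_k+(r_k-1/k)(\Sigma_k-\E\Sigma_k)$ and variance $(1-r_k)\sigma_k^2$. Its expected squared distance from $g_k$ is $O(1/n)$, and Lemma~\ref{lem:chain} applies.

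Thus there is a vector $\xi'$ with law $q:=\bigotimes_{k\le N}q_k$, independent of $\F_N$, which has the same coordinates $\eta_k$ as $Y$ with probability at least $1-C\alpha^{1/3}$. On this event
\begin{equation}\label{shift}
Y_k=\xi'_k+\frac\gamma n\quad(k\le N),\qquad\gamma:=\frac nN\Big(\log\det S_N-\sum_{k\le N}\xi_k'\Big).
\end{equation}
By Lemma~\ref{lem:small} and $\E\xi'_k=\psi_k+O(1/n)$ we have $\E\gamma^2\le C/\alpha$.

\medskip
\emph{Step 3: cutting off the shift.} Let $\chi_*=\chi\circ V'$, where $\chi:\R\to[0,1]$ is smooth, equal to one below $\alpha(1-2h)$ and zero above $\alpha(1-h)$. Put $\bar\chi=1-\chi_*$. On the event~\eqref{shift} we have $Y_k-\gamma\chi_*(Y_k)/n=\Theta(\xi')_k$, where
\[
\Theta(\xi')_k:=\xi'_k+\frac\gamma n\,\bar\chi\Big(\xi'_k+\frac\gamma n\Big).
\]
Given $\F_N$, the number $\gamma$ is an affine function of $\xi'$, and $\Theta$ is a fixed map of $\R^N$. We show that it nearly preserves $q$.

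The convex set $\Omega=\{\max_k|\xi'_k-\psi_k|\le n^{-2/5},\ |\gamma|\le1/\alpha\}$ has probability at least $1-C\alpha-o(1)$. On $\Omega$ at most $3hN$ coordinates are moved. The derivative of $\Theta$ is the sum of the diagonal matrix with entries $1+\gamma\bar\chi'(\xi'_k+\gamma/n)/n$ and a matrix of rank one and norm $O(\sqrt h)$. So $\Theta$ is injective on $\Omega$ for small $h$, and Taylor's formula gives
\[
\log R=\gamma W+O_\alpha(\sqrt h)+o(1),
\]
where
\[
R:=\frac{q(\Theta(\xi'))\det\nabla\Theta(\xi')}{q(\xi')},\qquad W:=\frac1n\sum_{k\le N}\big((k-nV')\bar\chi+\bar\chi'\big)(\xi_k').
\]
Integration by parts shows that the independent summands of $nW$ are centred with variance $\E(nV''\bar\chi^2+\bar\chi'^2)(\xi'_k)$. Hence $\E W^2\le Ch+o(1)$. By a change of variables,
\[
\E\,\dTV(\Law(\Theta(\xi')|\F_N),q)\le1-\E[\min(1,R);\Omega].
\]
The right hand side is at most $C\alpha$ in the limit $n\to\infty$ followed by $h\to0$.

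We finally put $G=\sum_iG_i+\gamma\chi_*\mathbf 1_{|\gamma|\le1/\alpha}$. By Eq.~\eqref{rigid}, with probability $1-o(1)$ the last term vanishes at all $Y_k$ with $k>N$, and the other terms vanish at all $Y_k$ with $k\le N$. The variables $Z_k$ of Step~1 are $\F_N$-measurable. So the three steps combine, and the total error is below $\epsilon$ if we choose first $\alpha$, then $h$ and then $1/n$ small.
\end{proof}

\subsection{Coupling of the Phases}\label{sub:phases}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take the coupling of Lemma~\ref{lem:radii}. By Eqs.~\eqref{mono} and~\eqref{rigid}, the following holds with probability $1-o(1)$ for both $Y$ and $\xi$. Each coordinate with a label $k\in\K$ is within $n^{-2/5}$ of $\psi_k$. Those with labels below $\K$ are at most $\psi(2\delta_-)+2n^{-2/5}$, and those with labels above $\K$ are at least $\psi(1-2\delta_+)-2n^{-2/5}$. Then the label of rank $j\in\J$ is $j+O(n^{3/5})$ and belongs to $\K$.

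The map $y\mapsto y-G(y)/n$ is increasing. So if also Eq.~\eqref{radii} holds, the two vectors have the same bijection $\sigma|_\J$ and the same set $A$ in Lemma~\ref{lem:phase}. Their ordered values are $y_j$ and
\[
y_j'=y_j-G(y_j)/n,\qquad j\in\J .
\]
We have to show that $\pi:=\pi_{A,y}$ and $\pi':=\pi_{A,y'}$ are close.

For a bijection $\tau:\J\to A$ put $e_k=y_{\tau^{-1}(k)}-\psi_k$. We call $\tau$ \emph{$r$-regular for $y$} if
\[
\max_{k\in A}|e_k|\le rn^{-2/5},\qquad\max_l\Big|\sum_{k\in A,\,k\le l}\Big(V''(\psi_k)e_k^2-\frac1n\Big)\Big|\le rn^{-1/6}.
\]
This notion does not involve $G$. The independent variables $V''(\psi_k)(\xi_k-\psi_k)^2$ have mean $1/n+O(n^{-3/2})$ and variance $O(n^{-2})$. The set $A$ differs from $\J$ in $O(n^{3/5})$ labels, which contribute $O(n^{-1/5})$ to the sums. By Kolmogorov's maximal inequality, the true bijection of $\xi$ is therefore $1$-regular for $y'$ with probability $1-o(1)$. Since $|y_j-y'_j|\le C_\epsilon/n$, a bijection which is $r$-regular for one of the two vectors, $r\le2$, is $(r+1)$-regular for the other.

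Let $\mathcal E$ be the intersection of all these events, so that $\PP(\mathcal E)\geq1-2\epsilon$. On $\mathcal E$ the true bijection is $2$-regular for $y$ and for $y'$. We apply Lemma~\ref{lem:phase}(a) to $Y$ and to $\xi$ separately. It shows that the $\pi$-mass of the bijections which are not $2$-regular for $y$ has mean at most $2\epsilon$, and likewise for $\pi'$ and $y'$. Hence the set $\mathcal R$ of the bijections which are $3$-regular for $y$ satisfies
\begin{equation}\label{Rmass}
\E[\pi(\mathcal R^c)+\pi'(\mathcal R^c);\mathcal E]\le4\epsilon .
\end{equation}

On $\mathcal E$ we have, with constants independent of $\tau$,
\begin{align*}
\log\frac{\pi'(\tau)}{\pi(\tau)}&={\rm const}-\sum_{j\in\J}\frac{\tau(j)}nG(y_j)\\
&={\rm const}+\sum_{k\in A}\int_{\psi_k}^{\psi_k+e_k}\Big(V'(t)-\frac kn\Big)G'(t)\,dt .
\end{align*}
Indeed, the sum of the integrals of $V'G'$ depends only on the two sets of endpoints and not on their pairing. Recall that $V'(\psi_k)=k/n$. For $\tau\in\mathcal R$, Taylor's formula and summation by parts turn the last sum into
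\[
\frac12\sum_{k\in A}G'(\psi_k)V''(\psi_k)e_k^2+O_\epsilon(n^{-1/5})=\frac1{2n}\sum_{k\in A}G'(\psi_k)+O_\epsilon(n^{-1/6}).
\]
Thus $\pi'/\pi$ is constant on $\mathcal R$ up to a factor $1+o(1)$. Together with Eq.~\eqref{Rmass} this gives $\E[\dTV(\pi,\pi');\mathcal E]\le4\epsilon+o(1)$.

By the Cauchy--Schwarz inequality and Parseval's identity, the two laws of the phases satisfy
\[
\dTV\big(|\Psi_{A,y}|^2,|\Psi_{A,y'}|^2\big)\le\|\Psi_{A,y}-\Psi_{A,y'}\|_{L^2}=\dH(\pi,\pi')\le\sqrt{2\dTV(\pi,\pi')} .
\]
Given $(Y,\xi,G)$ we couple the two vectors of phases maximally. By Lemmas~\ref{lem:label} and~\ref{lem:phase}(b) the resulting points have the laws of $(z_j)_{j\in\J}$ and $(w_j)_{j\in\J}$. Their moduli are bounded on $\mathcal E$, so Eq.~\eqref{coupling} fails with probability at most $2\epsilon+\sqrt{8\epsilon}+o(1)$. We sample $X$ and the remaining points of the gas from their conditional laws and rename $\epsilon$.
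\end{proof}

\section{Implications for the Spectral Statistics}\label{sec:impl}

Every limit theorem for the points $(w_j)_{j\in\J}$ which is insensitive to the maps $\Phi_G$ now holds for the eigenvalues as well. We single out two consequences which use the coupling of the whole configuration. The first one concerns random singular values.

\begin{corollary}[Independence from the Singular Values]\label{cor:indep}
Let $X$ be bi-unitarily invariant with random squared singular values $a$, and fix $\delta_\pm$. Suppose that there are non-random potentials $V_n$ with
\begin{equation}\label{tight}
\lim_{L\to\infty}\liminf_{n\to\infty}\PP\big((a,V_n)\text{ is matched with constant }L\big)=1 .
\end{equation}
Then the conclusion of Theorem~\ref{thm:main} holds with a gas $w$ which is independent of $a$.

In particular, let $f_n$ be uniformly bounded functions of $(z_j)_{j\in\J}$ whose Lipschitz constants in the maximum norm are $o(n)$. Then
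\begin{equation}\label{mixing}
\sup_{B}\big|\E[f_n(z);a\in B]-\E f_n(w)\,\PP(a\in B)\big|\longrightarrow0,
\end{equation}
where the supremum runs over all Borel sets $B\subset\R_+^n$.
\end{corollary}

\begin{proof}
Choose $L$ such that the probability in Eq.~\eqref{tight} exceeds $1-\epsilon/2$ for large $n$. Given a matched $a$ we apply Theorem~\ref{thm:main} with $\epsilon/2$, and otherwise we sample $w$ independently. The construction consists of maximal couplings and conditional sampling, so it is measurable in $a$. The conditional law of $w$ is the same for every $a$, which is the asserted independence. On the event~\eqref{coupling} we have $f_n(z)-f_n(w)=o(1)$. Letting $\epsilon\to0$ gives Eq.~\eqref{mixing}.
\end{proof}

For instance, $f_n$ may be a bounded Lipschitz function of the smallest gap among these points multiplied by $n^{3/4}$, which is its natural scale~\cite{Charlier}. For $\delta_+=0$ it may be such a function of the spectral radius on the scale $(n\log n)^{-1/2}$. These statistics are then asymptotically independent of \emph{every} statistic of the singular values, such as the largest one.

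\begin{examples}[Ensembles with Rigid Singular Values]
Suppose that the empirical law of $a$ converges in probability to a measure $\mu$ as in Remark~\ref{rem:scope}, and that
\begin{equation}\label{varbound}
\Var\sum_if(a_i)\le C\,{\rm Lip}(f)^2
\end{equation}
for all Lipschitz functions $f$. Then Eq.~\eqref{tight} holds for all admissible $\delta_\pm>0$. To see this, let $a'$ be an independent copy of $a$. By Eq.~\eqref{varbound} each derivative of $F_a-F_{a'}$ is $O(1/n)$ in $L^2$, for $x\in\I$ and $\varrho$ in a compact subset of $(0,\infty)$. The Sobolev embedding and the implicit function theorem show that $n\|\psi_a-\psi_{a'}\|_{C^2(\I)}$ is tight. We freeze a typical value of $a'$ and take its potential from Lemma~\ref{lem:profile}. If $\|a\|\le C$ with probability tending to one, the same argument applied to $\min(a_i,C)$ allows $\delta_+=0$, and similarly for $\delta_-$.

This covers the Feinberg--Zee ensembles with density proportional to $\exp(-n\tr v(X^*X))$, where $v$ is any non-constant polynomial with positive leading coefficient. Here we may take $\delta_+=0$ and any small $\delta_->0$. Indeed $a$ is an orthogonal polynomial ensemble, and Eq.~\eqref{varbound} follows from the Christoffel--Darboux formula and the boundedness of the recurrence coefficients, cf.\ Ref.~\cite{PS}. The number of intervals in the support of $\mu$ plays no role.
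\end{examples}

The second consequence uses that $\Phi_G$ is close to the identity together with its derivative. Let $\sigma_V$ be the rotation invariant probability measure which gives mass $x$ to the disk of squared radius $e^{\psi(x)}$, for $0\le x\le1$. It is the equilibrium measure of the gas.

\begin{corollary}[Distances and Characteristic Polynomial]\label{cor:char}
Let $\delta_\pm=0$.
\begin{enumerate}[(a)]
\item On the event~\eqref{coupling} we have $|w_i-w_j|=(1+O_\epsilon(1/n))|z_i-z_j|$ for all $i,j$. Moreover, after enlarging $C_\epsilon$,
\[
\frac1{C_\epsilon}\prod_{j=1}^n|\Phi_G(z)-w_j|\le|\det(z-X)|\le C_\epsilon\prod_{j=1}^n|\Phi_G(z)-w_j|\qquad\text{for all }z\in\C .
\]
\item Let $V$ be smooth and independent of $n$, and let $\mathbb D$ be a closed disk in the interior of the support of $\sigma_V$. Then, in probability,
\[
\frac1{\log n}\max_{z\in\mathbb D}\Big(\log|\det(z-X)|-n\int\log|z-\zeta|\,d\sigma_V(\zeta)\Big)\longrightarrow\frac1{\sqrt2}.
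\]
\end{enumerate}
\end{corollary}

\begin{proof}
The map $z\mapsto\Phi_G(z)-z$ has Lipschitz constant $O_\epsilon(1/n)$ on $\C$. Hence $\Phi_G$ multiplies every distance by $1+O_\epsilon(1/n)$, and a product of $n$ such factors is bounded above and below. This is (a).

For the gas, the limit in (b) is the case $\beta=2$ of Peilen's theorem~\cite[Theorem~1]{Peilen}. That theorem asks for a confining $C^5$ potential on $\R^2$ with positive Laplacian on the coincidence set, and for a connected droplet with regular $C^{2,\alpha}$ boundary. Our droplet is an annulus, and the only obstacle is the singularity of $V(\log|w|^2)$ at the origin. We therefore change $V$ smoothly on $(-\infty,\psi(0)-1)$, such that it stays above $V(\psi(0)-1)$ there and is constant near $-\infty$. For both potentials the densities~\eqref{qk} give exponentially small mass to this half line. So the law of the gas changes by $o(1)$ in total variation.

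The logarithmic potential of $\sigma_V$ is Lipschitz, and for large $n$ the set $\Phi_G(\mathbb D)$ lies between two fixed disks inside the droplet. Thus (b) follows from (a).
\end{proof}

The limit in (b) was known for the Ginibre ensemble~\cite{Lambert} and for matrices with independent entries~\cite{CL}. Part (a) contains more. Any expansion of the maximum for the gas with a tight remainder, if it is stable under displacements of the domain by $O(1/n)$, carries over to $X$.

\section{Conclusions and Outlook}\label{sec:concl}

At finite $n$ the law of the eigenvalues determines all singular values~\cite{KK}. Theorem~\ref{thm:main} shows how little of this information is visible in the positions of the eigenvalues when $n$ is large. Two vectors $a$ matched with the same potential produce spectra which can be coupled at distance $O(1/n)$, whatever the local arrangement of their entries. In this sense the Coulomb gas, which is exact for polynomial ensembles of derivative type, describes the general bi-unitarily invariant ensemble as well.

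Several questions remain. Our proof gives no useful dependence of $C_\epsilon$ and $n_0$ on $\epsilon$, and the function $G$ depends on auxiliary cutoffs. It would be interesting to find a canonical choice of $G$ and its limit law. At a hard edge we have discarded the innermost eigenvalues, which are those whose correlations with the smallest singular values are studied in Ref.~\cite{Allard}. One may ask how few of them need to be discarded. Finally, our coupling of the phases relies on the determinant in Definition~\ref{def:label}, and we do not know a substitute for real or quaternion matrices.

\end{document}
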